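\documentclass{amsart}

\usepackage{amssymb, amsthm, amsmath}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\lin}{\mathcal L}
\newcommand{\jcal}{\mathcal J}
\newcommand{\mcal}{\mathcal M}
\newcommand{\rcal}{\mathcal R}
\newcommand{\scal}{\mathcal S}
\newcommand{\zcal}{\mathcal Z}
\newcommand{\bz}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Self-shrinkers of every genus with one end]{Complete Embedded Self-Shrinkers of Every Genus with One Conical End}
\author{Claude}
\date{Autonomous unpublished manuscript}

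\begin{abstract}
For every $g\geq 1$, we construct a complete embedded self-shrinker in $\R^3$ of genus $g$ with exactly one end, and we prove that this end is asymptotic to a smooth cone. Such surfaces were previously known only for sufficiently large $g$. Our examples have entropy less than $2$ and desingularize a pair of orthogonal planes. The example of genus one has the symmetries of Ilmanen's $2$-saddle.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the topology of complete embedded surfaces in $\R^3$ that solve the self-shrinker equation
\begin{equation}
\label{eq:shrinker}
\mathbf H+\tfrac12 X^{\perp}=0,
\end{equation}
where $\mathbf H$ is the mean curvature vector and $X^\perp$ is the normal part of the position vector. The solutions are the critical points of the Gaussian area
\[
F(M)=\frac1{4\pi}\int_M e^{-|X|^2/4},
\]
and $F(M)$ is also the entropy of a self-shrinker $M$ \cite{CM}.

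Self-shrinkers model the singularities of the mean curvature flow \cite{Hu}, so one would like to know which topological types occur. In genus zero, Brendle \cite{Br} showed that the plane, the sphere, and the cylinder are the only ones. On numerical evidence, Ilmanen \cite{Il} predicted examples of every genus with one end. These are the $m$-saddles, which have genus $m-1$ and a symmetry group of order $4m$.

Nguyen \cite{Ng} and Kapouleas, Kleene, and M{\o}ller \cite{KKM} constructed the $m$-saddles for large $m$ by desingularizing a sphere and a plane. Buzano, Nguyen, and Schulz \cite{BNS} then found noncompact self-shrinkers of every genus with dihedral symmetry by min-max, and Hoffman, Mart\'in, and White \cite{HMW} obtained such surfaces as blow-ups of compact flows. For small genus, these constructions do not exclude additional ends, conical or cylindrical. It is conjectured in \cite{BNS} that there is only one end, and this is proved there for sufficiently large genus. To our knowledge, no self-shrinker with exactly one end was known for any specified positive genus. We remove the restriction on the genus.

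\begin{theorem}
\label{thm:one}
There is a constant $c>0$ such that, for every integer $g\geq1$, there exists a surface $M_g\subset\R^3$ with the following properties:
\begin{enumerate}
\item $M_g$ is smooth, connected, complete, and properly embedded, and it satisfies \eqref{eq:shrinker}.
\item $M_g$ has genus $g$ and exactly one end.
\item $M_g$ is asymptotically conical: as $\lambda\to0$, the surfaces $\lambda M_g$ converge in $\R^3\setminus\{0\}$, smoothly and with multiplicity one, to the cone over a smooth simple closed curve.
\item $M_g$ is invariant under the reflections across $\{x=0\}$ and $\{y=0\}$, and under the half-turn about the line $\{x=y,\ z=0\}$, which it contains.
\item $F(M_g)\leq 2-c/g$.
\item As $g\to\infty$, the surfaces $M_g$ converge to the pair of planes $\{|x|=|y|\}$, as varifolds and smoothly away from the $z$-axis.
\end{enumerate}
\end{theorem}

The symmetries in (iv) are those of the $2$-saddle, so $M_1$ settles the case $m=2$ of the existence problem left open in \cite{Ng}. Together with the plane, the surfaces $M_g$ realize every genus. For large $g$ they differ from the surfaces of \cite{Ng,KKM,BNS}, by (vi). We do not prove that the surfaces of \cite{BNS} have one end. In particular, for small $m\geq3$, the existence of a one-ended example of genus $m-1$ with the full group of order $4m$ remains open.

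The same proof gives a second family.

\begin{theorem}
\label{thm:two}
For every $g\geq1$, there is a connected, properly embedded self-shrinker of genus $g$ with entropy less than $2$ and exactly two ends, both asymptotically conical. It is invariant under the reflections across the three coordinate planes.
\end{theorem}

Two-ended examples with prismatic symmetry are due to Ilmanen and White \cite{IW} and to Ketover \cite{Ke}. Examples of large genus with any number of ends are due to Shao and Zou \cite{SZ}.

We now outline the construction. A model for our surfaces is
\[
y^2-x^2=p(z),
\]
where $p$ has $N$ simple zeros. It bounds a region that grows with $|x|$ and shrinks with $|y|$, and we call such regions \emph{monotone}. Monotonicity controls the ends. We show in Section \ref{sec:monotone} that a self-shrinker with $F<2$ that bounds a monotone region and meets the $z$-axis in $N\geq 3$ points has only conical ends. It has genus $g$ and one end if $N=2g+1$, and genus $g$ and two ends if $N=2g+2$. The task is therefore to prescribe $N$.

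We replace the Gaussian area by its Allen--Cahn approximation, whose gradient flow preserves monotonicity. The heights of the $N$ points become additional unknowns. They cut the axis into $N+1$ intervals, and we penalize the wrong phase along the planes $\{x=0\}$ and $\{y=0\}$ over each interval. Further parameters record whether the right phase is still present. In Section \ref{sec:diffuse}, Sperner's lemma gives a flow line along which no interval loses its phase, and hence a critical point. In Sections \ref{sec:limit} and \ref{sec:proof}, we pass to the limit and show that the penalty disappears.

\subsection{What is new in the construction}
Gluing needs large genus, and min-max in general gives only an upper bound for the genus. One could try to follow a family of mean curvature flows, as in \cite{CS}, but the topology need not simplify at a conical singularity \cite{HMW2}. Our penalty is designed to give both bounds on $N$ at once. It converges to a sheet lying in a plane of symmetry, and the surface together with this sheet is stationary for $F$. Wherever the prescribed pattern is violated, the density is at least $2$, which the bound $F<2$ forbids.

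\subsection{What is taken from earlier work}
The use of the Allen--Cahn equation to construct minimal surfaces follows Guaraco \cite{Gu}, and rests on the convergence theory of \cite{HT,RS,TT}. Monotonicity in two directions is familiar from the saddle solutions of that equation \cite{Ca}. Our penalty is a thickened version of a wetting energy \cite{Mo}. Treating the zeros of a solution as unknowns goes back to Nehari \cite{Ne}. The surfaces $M_g$ have the topology and symmetries of the minimal surfaces of Chen--Gackstatter type \cite{WW}, but unlike those they are embedded.

\subsection*{Remark}
In our normalization, the shrinking sphere has radius $2$. To compare with \cite{Ng}, dilate by $1/\sqrt2$ and rotate by $45^\circ$ about the $z$-axis.

\subsection{Notation}
\begin{itemize}
\item Points are written $X=(x,y,z)$, and $e_1,e_2,e_3$ is the standard basis.
\item The \emph{mirrors} are the planes $\{x=0\}$ and $\{y=0\}$. The \emph{axis} is their intersection.
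\item $d\gamma=\frac1{4\pi}e^{-|X|^2/4}dX$ and $\lin=\Delta-\frac12X\cdot\nabla$.
\item A function is \emph{monotone} if it is even in $x$ and in $y$, nondecreasing in $|x|$, and nonincreasing in $|y|$. A set $K$ is monotone if $\one_K$ is.
\item A \emph{varifold} $V$ is a Radon measure on pairs $(X,\pm\nu)$, where $\nu$ is a unit normal. It need not be rectifiable. Its weight is $\|V\|$ and its two-dimensional density is $\Theta(V,X)$.
\item $F_{X_0,t_0}(V)=\frac1{4\pi t_0}\int e^{-|X-X_0|^2/4t_0}\,dV$, so that $F=F_{0,1}$.
\item $\dv_\nu Y=\dv Y-\nu\cdot\nabla_\nu Y$ and $\dv_\gamma Y=\dv Y-\frac12X\cdot Y$.
\end{itemize}

\section{Weak self-shrinkers}
\label{sec:weak}

We call a varifold $V$ \emph{stationary} in an open set $U$ if
\[
\delta_FV(Y):=\frac1{4\pi}\int\Big(\dv_\nu Y-\frac12X\cdot Y\Big)e^{-|X|^2/4}\,dV=0
\]
for all smooth vector fields $Y$ with compact support in $U$. Equivalently,
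\begin{equation}
\label{eq:weak}
\int\dv_\nu Y\,dV=\frac12\int (X\cdot\nu)(Y\cdot\nu)\,dV
\end{equation}
for all such $Y$. The mean curvature is then locally bounded, and Allard's monotonicity formula \cite{Al} applies. Hence the density exists everywhere and is upper semicontinuous in $(V,X)$, and lines carry no mass. If $V$ is integral, the density is at least $1$ on its support.

Let $\varphi$ and $\psi$ be cut-off functions, with $\psi=1$ near $0$. Taking $Y=\varphi(X)\psi(x/r)\,xe_1$ in \eqref{eq:weak} and letting $r\to0$, we find
\begin{equation}
\label{eq:tangent}
\nu=\pm e_1\quad\text{$V$-almost everywhere over }\{x=0\}.
\end{equation}
The same holds for the other mirror, and for varifolds that are stationary for the Euclidean area.

The next lemma is standard. We recall the proof because our varifolds are not known to be rectifiable.

\begin{lemma}
\label{lem:huisken}
Let $V$ be stationary in $\R^3$ with $F(V)<\infty$. Then $\|V\|(B_R)\leq CF(V)R^2$ for $R\geq1$, and
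\[
\Theta(V,q)\leq F_{\lambda q,\,1-\lambda^2}(V)\leq F(V)\qquad (q\in\R^3,\ 0<\lambda<1).
\]
\end{lemma}

\begin{proof}
Let $t\geq1$ and let $\varphi$ be a nonincreasing radial cut-off function. With $Y=\varphi e^{-|X|^2/4t}X$, equation \eqref{eq:weak} gives
\[
\int\varphi e^{-|X|^2/4t}\Big(2-\frac{|X|^2}{2t}\Big)\,dV\geq0.
\]
So $t^{-1}\int\varphi e^{-|X|^2/4t}\,dV$ is nonincreasing in $t$. Thus $F_{0,t}(V)\leq F(V)$, and the area bound follows.

We may now use test fields with Gaussian decay. Let $V_t=\sqrt{-t}\,V$ and let $\Phi$ be the backward heat kernel centered at $(X_0,t_0)$, with $t_0\leq0$. Huisken's computation \cite{Hu} uses only \eqref{eq:weak}, and yields
\begin{equation}
\label{eq:huisken}
\frac d{dt}\int\Phi\,dV_t=-\int\Big(\frac{X\cdot\nu}{2t}+\frac{(X-X_0)\cdot\nu}{2(t_0-t)}\Big)^2\Phi\,dV_t .
\end{equation}
For $(X_0,t_0)=(q,-1)$ and $t=-\lambda^{-2}$, the integral on the left is $F_{\lambda q,1-\lambda^2}(V)$. It tends to $\Theta(V,q)$ as $\lambda\to1$ and to $F(V)$ as $\lambda\to0$.
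\end{proof}

For a unit vector $v$, we write
\[
\Theta_\infty(V,v)=\lim_{\lambda\to\infty}F_{\lambda v,1}(V)
\]
for the Gaussian density of the flow $V_t$ at $(v,0)$. By \eqref{eq:huisken}, it is at most $F(V)$.

We say that $V$ \emph{bounds} a set $K$ of locally finite perimeter in $U$ if $V$ is integral in $U$ and its multiplicity is odd almost everywhere on $\pd^*K$ and even almost everywhere else. By the theorems of Allard \cite{Al} and White \cite{Wh3}, this property passes to limits of varifolds with locally bounded mass and first variation.

\begin{lemma}
\label{lem:regular}
Suppose that $V$ is stationary and bounds $K$ in $U$. Near every point of its support in $U$ with $\Theta<2$, it is an embedded real analytic surface of multiplicity one.
\end{lemma}

\begin{proof}
A tangent cone at such a point bounds a set and has density less than $2$ everywhere. Its link is a geodesic net \cite{AA} of multiplicity one. A vertex of the net would have valence $3$, which is impossible for a boundary. The link is therefore a union of disjoint great circles, that is, a single one. Allard's regularity theorem applies.
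\end{proof}

We also need the locality of the mean curvature \cite{Sc}: if an integral varifold $V$ has mean curvature in $L^2_{loc}$ and $S$ is a $C^2$ surface, then the mean curvature vectors of $V$ and $S$ agree $\|V\|$-almost everywhere on $S$.

\section{Monotone self-shrinkers}
\label{sec:monotone}

\begin{definition}
A \emph{monotone shrinker} is a smooth, properly embedded, possibly empty solution $M$ of \eqref{eq:shrinker} with $F(M)<\infty$, which is the common boundary of an open monotone set $K$ and of $\R^3\setminus\overline K$.
\end{definition}

If $\nu$ points out of $K$, then $\nu_1\leq0$ for $x>0$ and $\nu_2\geq0$ for $y>0$. The surface $M$ is nowhere tangent to a mirror. Otherwise it would locally coincide with the mirror, by symmetry, and the reflection would exchange its two sides. Hence $M$ meets the mirrors and the axis orthogonally.

\subsection{The ends and the genus}

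\begin{lemma}
\label{lem:ends}
Let $M$ be a monotone shrinker and suppose that $\Theta_\infty(M,v)<2$. As $\lambda\to\infty$, the surfaces $M-\lambda v$ subconverge, smoothly and with multiplicity one, to the empty set, a plane, or the cylinder of radius $\sqrt2$ about $\R v$. If $v=\pm e_3$, the limit is empty and $\Theta_\infty(M,v)=0$.
\end{lemma}

\begin{proof}
The surface $M-\lambda v$ is the slice at time $-1$ of a parabolic dilation of the flow $\sqrt{-t}M$ about $(v,0)$. A tangent flow at this point is self-similar and invariant under translations along $v$ \cite{Wh1}. Its slice at time $-1$ is stationary, bounds a set \cite{Wh3}, and has $F=\Theta_\infty(M,v)<2$.

By Lemmas \ref{lem:huisken} and \ref{lem:regular}, this slice is smooth and has multiplicity one. If it is not empty, it is the product of $\R v$ with an embedded shrinking curve, which is a line or a circle \cite{AL}. The convergence is smooth by the local regularity theorem \cite{Wh2}.

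If $v=\pm e_3$, the limit is again a monotone shrinker. It is not a plane containing the axis, since it must meet the axis orthogonally. It is not the cylinder, on which $\nu_1\nu_2>0$ for $x,y>0$.
\end{proof}

\begin{proposition}
\label{prop:topology}
Let $M$ be a monotone shrinker with $F(M)<2$ that meets the axis in exactly $N\geq3$ points. Write $N=2g+\iota$ with $\iota\in\{1,2\}$. Then $M$ is connected, has genus $g$ and exactly $\iota$ ends, and is asymptotically conical.
\end{proposition}

\begin{proof}
Each component has $F\geq1$ by Lemma \ref{lem:huisken}, so $M$ is connected. The components of $\nu$ satisfy
\[
\Delta_M\nu_i-\tfrac12X\cdot\nabla_M\nu_i+|A|^2\nu_i=0
\]
(see \cite{CM}). If $\nu_1$ vanished somewhere in $\{x>0\}$, it would vanish identically, by the strong maximum principle and analyticity. Then $M$ would be a plane or a cylinder, and $N\leq2$. The same applies to $\nu_2$. Thus
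\begin{equation}
\label{eq:strict}
\nu_1<0\ \text{ for }x>0,\qquad \nu_2>0\ \text{ for }y>0.
\end{equation}

Let $Q=M\cap\{x,y\geq0\}$. At height $z$, let $\Gamma_z$ be the boundary of the quadrant, which consists of two half-lines. For $p\geq0$, let $S_{p,z}$ be the segment from $(p,0,z)$ to $(0,p,z)$. Along $\Gamma_z$ and $S_{p,z}$, the function $\one_K$ changes in one direction only, and off the axis the crossings of $M$ are transverse by \eqref{eq:strict}. So each of these curves meets $M$ at most once. Moreover, $S_{p,z}$ meets $M$ exactly when $\Gamma_z$ meets $M$ at a distance $p_0(z)\leq p$ from the axis.

It follows that the proper map $(z,x+y)$ is a homeomorphism from $Q$ onto $\{(z,p):z\in Z,\ p\geq p_0(z)\}$, where $Z$ is the set of heights attained by $M$. This set is an interval. The function $z$ is injective on the one-dimensional manifold $\pd Q$, so $Z$ is open and $p_0$ is continuous. Hence $Q$ is a closed half-plane.

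Compactify $Q$ by one point. We obtain a disk with $N+1$ vertices, whose edges lie alternately in the two mirrors. The two edges at infinity lie in different mirrors if $N$ is odd, and in the same mirror if $N$ is even. The four reflected disks therefore form a closed surface, and $M$ is the complement of $\iota$ points in it. The Euler characteristic of this surface is
\[
(N+\iota)-2(N+1)+4=2-2g .
\]

Next we show that no cylinder occurs in Lemma \ref{lem:ends}. Suppose that one does. Then $v$ is not vertical. After a reflection, and possibly exchanging $x$ with $y$ and $K$ with its complement, we may assume that $v_1>0$. The limit of $K-\lambda v$ is then nondecreasing in $x$, which forces $v=e_1$. It is also nonincreasing in $|y|$, so it is the solid cylinder.

Since $K$ grows with $|x|$, we conclude that $\phi=y^2+z^2-2\leq0$ on all of $M$. But
\[
\Delta_M\phi-\tfrac12X\cdot\nabla_M\phi=-\phi+2\nu_1^2 .
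\]
The left side has Gaussian integral zero, and the right side has positive Gaussian integral by \eqref{eq:strict}. This is a contradiction.

Hence $\Theta_\infty(M,v)\leq1$ for every $v$. By \cite{Wh2}, the flow $\sqrt{-t}M$ extends smoothly and with multiplicity one to $t=0$ in $\R^3\setminus\{0\}$. Its final slice is a smooth cone whose link has one component for each end.
\end{proof}

\subsection{Points on the axis}
We will obtain $M$ as a limit of varifolds that may contain sheets of small density in the mirrors. The next proposition shows that points on the axis neither merge nor escape in such a limit.

\begin{proposition}
\label{prop:points}
Let $W_k$ be stationary varifolds in $\R^3$ with $F(W_k)\leq2$, invariant under the reflections across the mirrors. Suppose that:
\begin{enumerate}
\item $\Theta(W_k,\cdot)\geq1$ at all points of the support that are off the mirrors,
\item $\Theta(W_k,\cdot)\geq1$ at $N$ distinct points of the axis,
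\item $W_k$ converges to a monotone shrinker $M$ of multiplicity one, with $\Theta_\infty(M,\pm e_3)<2$.
\end{enumerate}
Then $M$ meets the axis in at least $N$ points.
\end{proposition}

\begin{proof}
Let $q_k$ be one of the points in (ii). Suppose that $q_k=|q_k|e_3$ with $|q_k|\to\infty$. For every fixed $p>0$, Lemma \ref{lem:huisken} gives
\[
1\leq F_{pe_3,\,1-p^2/|q_k|^2}(W_k)\longrightarrow F_{pe_3,1}(M).
\]
This contradicts $\Theta_\infty(M,e_3)=0$. The negative half-axis is treated in the same way. So the points are bounded, and their limits lie on $M$ by upper semicontinuity.

Suppose that two of them, $q_k$ and $q_k'$, converge to the same point $q$. For any $r_k\to0$, the varifolds $(W_k-q_k)/r_k$ subconverge to a varifold $C$ that is stationary for the Euclidean area. Since $\Theta(W_k,q_k)\geq1$ and $\Theta(M,q)=1$, the monotonicity formula shows that all the area ratios of $C$ about $0$ are equal to $1$. Hence $X\cdot\nu=0$ almost everywhere on $C$. If $\Theta(C,p)\geq1$, the area ratios about $p$ are also equal to $1$. Therefore
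\begin{equation}
\label{eq:split}
\Theta(C,p)\geq1\quad\Longrightarrow\quad p\cdot\nu=0\quad C\text{-almost everywhere}.
\end{equation}

Fix a cut-off function $\varphi$ equal to $1$ near $0$. Let $\vartheta_k(r)$ be the average of $\nu_3^2$ with respect to $\varphi(|X-q_k|/r)\,dW_k$, which is continuous in $r$. Taking $r_k=|q_k-q_k'|$ and $p=\pm e_3$ in \eqref{eq:split}, we see that $\vartheta_k(|q_k-q_k'|)\to0$. On the other hand, $M$ is horizontal at $q$, so $\lim_k\vartheta_k(r)>1/2$ for every small fixed $r$. We can therefore choose $r_k\to0$ with $\vartheta_k(r_k)=1/2$.

Let $C$ be the corresponding limit. If its support contains a point $p$ off the mirrors, then $\Theta(C,p)\geq1$ by (i). By \eqref{eq:split} and symmetry, $\nu$ is orthogonal to the four vectors $(\pm p_1,\pm p_2,p_3)$, so $\nu_3^2=1$ almost everywhere. Otherwise $C$ is supported in the mirrors, and $\nu_3=0$ almost everywhere by \eqref{eq:tangent}. Both cases contradict $\vartheta_k(r_k)=1/2$.
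\end{proof}

\section{Construction of the diffuse surfaces}
\label{sec:diffuse}

We fix $N\geq3$. The construction depends on three small parameters: the width $\eps$ of the interface, the thickness $\eta$ of the penalized layers, and a threshold $\kappa$ for the size of the necks.

\subsection{The functional}
Define
\[
u^*(x,y,z)=\begin{cases}-u(y,x,-z)&\text{if $N$ is odd},\\ u(x,y,-z)&\text{if $N$ is even}.\end{cases}
\]
Our unknowns $(u,\bz,s)$ range over the closed convex set $\mcal\times\zcal\times\scal$, where
\begin{align*}
\mcal&=\{u\in H^1(\gamma): u\text{ is monotone},\ |u|\leq1,\ u^*=u\},\\
\zcal&=\{(z_1,\dots,z_N)\in\R^N: z_1\leq\dots\leq z_N,\ z_{N+1-i}=-z_i\},\\
\scal&=\{(s_0,\dots,s_N)\in[0,3]^{N+1}: s_{N-j}=s_j\}.
\end{align*}
We put $z_0=-\infty$, $z_{N+1}=\infty$, and
\[
I_j=(z_j,z_{j+1}),\qquad \ell_j=\int_{I_j}e^{-z^2/4}\,dz\qquad(0\leq j\leq N).
\]
The axis is meant to lie in the phase $u=1$ over the even intervals, and in the phase $u=-1$ over the odd ones.

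The Allen--Cahn energy is
\[
E(u)=\frac34\int\Big(\frac\eps2|\nabla u|^2+\frac{(1-u^2)^2}{2\eps}\Big)d\gamma .
\]
The function $G(u)=\frac12+\frac34(u-u^3/3)$ increases from $0$ to $1$ on $[-1,1]$. It satisfies $G(-u)=1-G(u)$ and $E(u)\geq\int|\nabla G(u)|\,d\gamma$.

Let $\omega\geq0$ be smooth, even, nonincreasing on $[0,\infty)$, and supported in $[-1,1]$, with $\int_0^\infty\omega=1$. Set
\[
\rho(z)=\frac{\omega(z/\eta)}{2\eta},\qquad \chi_j=\one_{I_j}*\rho,\qquad
b(x)=\frac1{|\log\eta|}\int_{\eta^2}^{\eta}\omega(x/r)\frac{dr}{r^2}.
\]
Then $\sum\chi_j=1$. The function $b$ is even, nonincreasing in $|x|$, and supported in $[-\eta,\eta]$, and $\int_0^\infty b=1$. Since $xb(x)=|\log\eta|^{-1}\int_{x/\eta}^{x/\eta^2}\omega$, we have
\begin{equation}
\label{eq:log}
\int_\R\big(|xb|+|(xb)'|\big)\,dx\leq\frac C{|\log\eta|}.
\end{equation}
This logarithmic profile ensures that the penalty exerts no stress across the mirrors in the limit.

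\begin{definition}
Let
\[
\alpha(z)=\sum_{j\text{ even}}s_j\chi_j+3\sum_{j\text{ odd}}\chi_j,\qquad
\beta(z)=3\sum_{j\text{ even}}\chi_j+\sum_{j\text{ odd}}s_j\chi_j .
\]
The \emph{penalty} and the \emph{total energy} are
\begin{gather*}
P(u,\bz,s)=\int\Big(\alpha(z)b(x)G(u)+\beta(z)b(y)\big(1-G(u)\big)\Big)d\gamma,\\
\jcal=E+P-\kappa\sum_{j=0}^Ns_j .
\end{gather*}
\end{definition}

We compute the partial derivatives of $\jcal$ without the symmetry constraints. First, $\pd_{s_j}\jcal=a_j-\kappa$, where
\[
a_j=\begin{cases}\int\chi_j(z)b(x)G(u)\,d\gamma&\text{if $j$ is even},\\[2pt]
\int\chi_j(z)b(y)(1-G(u))\,d\gamma&\text{if $j$ is odd}.\end{cases}
\]
The number $a_j$ measures the cross-section of the neck over $I_j$. For $\eta\leq1$,
\begin{equation}
\label{eq:a}
a_j\leq C\int_{I_j}e^{-(|z|-1)_+^2/4}\,dz .
\end{equation}
Next, if $j$ is the even and $j'$ the odd element of $\{i-1,i\}$, then
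\begin{equation}
\label{eq:force}
\pd_{z_i}\jcal=\pm\big((3-s_j)w_i^+-(3-s_{j'})w_i^-\big),
\end{equation}
where
\[
w_i^+=\int\rho(z-z_i)b(x)G(u)\,d\gamma,\qquad w_i^-=\int\rho(z-z_i)b(y)(1-G(u))\,d\gamma .
\]
Finally, the Euler--Lagrange equation for $u$ is
\begin{equation}
\label{eq:EL}
\eps\lin u=(1-u^2)\Big(h-\frac{2u}\eps\Big),\qquad h=\alpha(z)b(x)-\beta(z)b(y).
\end{equation}

\subsection{Estimates on the energy}
If every neck is strongly penalized, the energy is at least that of two planes.

\begin{lemma}
\label{lem:corner}
If $\eta\leq 1$ and $s_j\geq2$ for all $j$, then $E+P\geq2$.
\end{lemma}

\begin{proof}
Fix a height $z$ and write $G=G(u(\cdot,\cdot,z))$. Integrating along quarter circles gives
\[
\int_{\R^2}|\nabla G|\,e^{-(x^2+y^2)/4}\geq4\int_0^\infty\big(G(r,0)-G(0,r)\big)e^{-r^2/4}\,dr .
\]
We have $\alpha,\beta\geq2$, $G(x,y)\geq G(0,y)$, and $G(x,y)\leq G(x,0)$. The contribution of the penalty at this height is therefore at least
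\[
4\int_0^\infty\big(G(0,r)+1-G(r,0)\big)e^{-r^2/4}\,dr .
\]
The sum is at least $4\sqrt\pi$. We conclude by integrating against $\frac1{4\pi}e^{-z^2/4}dz$.
\end{proof}

Let $n=\lfloor N/2\rfloor$. For $R>0$, the set $D=\{\bz\in\zcal:z_N\leq R\}$ is an $n$-simplex with facets
\[
D_0=\{z_1=-R\},\qquad D_j=\{z_j=z_{j+1}\}\quad(1\leq j\leq n).
\]

\begin{lemma}
\label{lem:family}
There is an absolute constant $c_0>0$ with the following property. Let $\delta=c_0/N$, and let $\eps$ and $\eta$ be small enough in terms of $N$. Then, for a suitable $R$, there is a continuous map $\bz\mapsto(u,\bz,s)$ from $D$ to $\mcal\times\zcal\times\scal$ such that $E+P\leq2-2\delta$ on $D$ and $s_j>2$ on $D_j$.
\end{lemma}

\begin{proof}
Let $d(z)=\frac12(-1)^j\dist(z,\{z_1,\dots,z_N\})$ for $z\in I_j$. Denote its positive and negative parts by $d_\pm\geq 0$, and set
\[
\phi=\max(|x|,d_+(z))-\max(|y|,d_-(z)),\qquad u=\tanh\frac{\phi}{\sqrt2\,\eps}.
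\]
The function $u$ belongs to $\mcal$ and depends continuously on $\bz$. Its energy density is
\[
\frac3{4\eps}\sech^4\Big(\frac\phi{\sqrt2\,\eps}\Big)\,\frac{|\nabla\phi|^2+2}4 .
\]
Consider a height with $d(z)>0$; the other case is symmetric. Then $\phi=y_0-|y|$ with $y_0=\max(|x|,d)$, and
\[
\frac3{4\eps}\int_\R\sech^4\Big(\frac{y_0-|y|}{\sqrt2\,\eps}\Big)e^{-y^2/4}\,dy\leq2\sqrt2\,e^{-x^2/4}+C\eps .
\]
The factor $(|\nabla\phi|^2+2)/4$ equals $1$ for $|x|>d$ and $13/16$ for $|x|<d$. Hence
\[
E(u)\leq2-\frac3{16}\cdot\frac{2\sqrt2}{4\pi}\int_\R e^{-z^2/4}\int_{|x|<|d(z)|}e^{-x^2/2}\,dx\,dz+C\eps .
\]
We have $|d|\geq1/(4N)$ on a subset of $[-1,1]$ of measure at least $1$. So $E(u)\leq2-3\delta+C\eps$ for a suitable $c_0$.

Now let $s_j=3(1-\ell_j/\mu)_+$, with $\mu>0$ small. Choose $R$ so large that $\ell_0<\mu/3$ on $D_0$. Then $s_j>2$ on $D_j$ for $0\leq j\leq n$.

It remains to estimate $P$. The heights within $\eta$ of some $z_i$ contribute at most $CN\eta$. At the other heights in an odd interval, $\phi\leq\eta-|y|$ on the support of $b(x)$, so these heights contribute at most $C(\eta+\eps)$ to the first term of $P$. The other heights in an even interval $I_j$ contribute at most $Cs_j\ell_j\leq3C\mu$ to that term. The second term is estimated in the same way. Altogether, $P\leq CN(\mu+\eta+\eps)$. We take $\mu$, $\eta$, and $\eps$ small.
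\end{proof}

\subsection{The critical points}
From now on, $\delta$ is as in Lemma \ref{lem:family} and $0<3(N+1)\kappa\leq\delta$.

\begin{proposition}
\label{prop:critical}
If $\eps$ and $\eta$ are small enough in terms of $N$, there is a triple $(u,\bz,s)\in\mcal\times\zcal\times\scal$ such that:
\begin{enumerate}
\item $u$ is a smooth solution of \eqref{eq:EL}, and $E+P\leq2-\delta$,
\item $w_i^+\leq3w_i^-\leq9w_i^+$ for $1\leq i\leq N$,
\item $a_j\geq\kappa$ for $0\leq j\leq N$,
\item for each $j$, we have $s_j=0$, or $s_j=2$, or $a_j=\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\Lambda$ so large that $\Lambda v+(1-v^2)(2v/\eps-h)$ is increasing in $v\in[-1,1]$ for every $\bz$, $s$, and $X$. Define
\[
\rcal(u,\bz,s)=(\Lambda-\eps\lin)^{-1}\Big(\Lambda u+(1-u^2)\Big(\frac{2u}\eps-h\Big)\Big).
\]
We have $h^*=h$, and $-h$ is monotone. The function to which the resolvent is applied is therefore monotone, invariant under $*$, and bounded by $\Lambda$. The operator $\Lambda(\Lambda-\eps\lin)^{-1}$ is an average of the operators $e^{\tau\lin}$. Each of these is a convolution with a Gaussian followed by a dilation, and so preserves these three properties. Thus $\rcal$ takes values in $\mcal$. It is Lipschitz, and its range is precompact because the resolvent is compact from $L^2(\gamma)$ to $H^1(\gamma)$.

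Consider the system
\[
\begin{cases}
\dot u=\rcal(u,\bz,s)-u,\\
\dot z_i=-\ell_{i-1}\ell_i\,\pd_{z_i}\jcal,\\
\dot s_j=(3-s_j)(\kappa-a_j)_+-s_j(2-s_j)_+(a_j-\kappa)_+ .
\end{cases}
\]
The right side is Lipschitz and respects the symmetries. It does not point out of $\mcal\times\zcal\times\scal$; note that $\dot z_i=\dot z_{i+1}=0$ when $z_i=z_{i+1}$. So the system defines a continuous semiflow on this set. Along it,
\begin{equation}
\label{eq:descent}
-\dot\jcal=\frac34\int\big(\eps|\nabla\dot u|^2+\Lambda\dot u^2\big)d\gamma+\sum_i\ell_{i-1}\ell_i(\pd_{z_i}\jcal)^2+\sum_j|\dot s_j|\,|a_j-\kappa| .
\end{equation}
Moreover, $\dot s_j\geq0$ when $s_j\geq2$. So once $s_j>2$, this remains true.

Start the flow from the family in Lemma \ref{lem:family}. Then $\jcal\leq2-2\delta$ at all times, and hence $E+P\leq2-\delta$. For $0\leq j\leq n$, let $C_j\subset D$ be the set of initial points for which $s_j\leq2$ at all times. This set is closed and does not meet $D_j$.

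The sets $C_j$ cover $D$. Otherwise, along some flow line all the $s_j$ would eventually exceed $2$, contradicting Lemma \ref{lem:corner}. By Sperner's lemma, closed sets $C_0,\dots,C_n$ that cover a simplex and satisfy $C_j\cap D_j=\emptyset$ have a common point. We thus obtain a flow line on which $s_j\leq2$ for all $j$ and all times.

Since $\jcal$ is bounded below, $\dot\jcal\to0$ along a sequence of times. By \eqref{eq:descent}, we have $(\kappa-a_j)_+\to0$ along this sequence. Then \eqref{eq:a} shows that $\bz$ stays bounded and that the $\ell_j$ stay away from zero. Since $\dot u\to0$ and $\rcal$ has precompact range, a subsequence converges. In the limit,
\[
u=\rcal(u,\bz,s),\qquad\pd_{z_i}\jcal=0,\qquad a_j\geq\kappa,\qquad s_j(2-s_j)(a_j-\kappa)=0 .
\]
This gives (i), (iii), and (iv). Finally, (ii) follows from \eqref{eq:force} and $0\leq s_j\leq2$.
\end{proof}

\section{The limit of the diffuse surfaces}
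\label{sec:limit}

\subsection{Admissible sequences}
To a smooth function $u$ we associate the varifold $V_u$ with weight $\frac34\eps|\nabla u|^2dX$ and normal $\nabla u/|\nabla u|$. We also define the discrepancy
\[
\xi=\frac34\Big(\frac\eps2|\nabla u|^2-\frac{(1-u^2)^2}{2\eps}\Big).
\]
The density of $\|V_u\|$ is the energy density plus $\xi$. It differs from $|\nabla G(u)|$ by at most $2|\xi|$. We use two known results.

\begin{theorem}
\label{thm:AC}
Let $\eps_k\to0$. Let $u_k:U\to[-1,1]$ be smooth functions on an open set $U\subset\R^3$ with locally bounded energy, and put $f_k=\eps_k\Delta u_k+2u_k(1-u_k^2)/\eps_k$.
\begin{enumerate}
\item \textup{(R\"oger and Sch\"atzle \cite{RS})} If $f_k^2/\eps_k$ is bounded in $L^1_{loc}$, then $\xi_k\to0$ in $L^1_{loc}$.
\item \textup{(Tonegawa and Tsukamoto \cite[Theorem 2.1]{TT})} Suppose that $f_k=\frac{\eps_k}2X\cdot\nabla u_k$, that $V_{u_k}\to V$, and that $G(u_k)\to\one_K$ in $L^1_{loc}$. Then $V$ is stationary and bounds $K$ in $U$, and $u_k\to\pm1$ locally uniformly off the support of $V$.
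\end{enumerate}
\end{theorem}

To a triple $(u,\bz,s)$ we associate one more varifold, which represents the penalty:
\[
\Pi(\varphi)=\int\Big(\alpha b(x)G(u)\,\varphi(X,\pm e_1)+\beta b(y)(1-G(u))\,\varphi(X,\pm e_2)\Big)dX .
\]

\begin{definition}
A sequence of triples from Proposition \ref{prop:critical}, with parameters $(\eps_k,\eta_k,\kappa_k)$, is \emph{admissible} if $\eps_k\to0$, $\eta_k\to0$, and $\xi_k\to0$ in $L^1_{loc}$.
\end{definition}

For a solution of \eqref{eq:EL}, we have $f=\frac\eps2X\cdot\nabla u+h(1-u^2)$. If $\eta$ is fixed, $h$ is bounded, so $f^2/\eps$ is locally bounded by a multiple of the energy density. By Theorem \ref{thm:AC}(i) and a diagonal argument, there is an admissible sequence with $\kappa_k=\kappa$ for each fixed $\kappa$.

Given an admissible sequence, we pass to a subsequence along which $G(u_k)\to\one_K$ in $L^1_{loc}$, $V_{u_k}\to V$, and $\Pi_k\to\Pi$. We also assume that $s^k$ converges and that each $z_i^k$ converges to some $z_i\in[-\infty,\infty]$. From now on, $I_j$ denotes the limit interval. We call
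\[
W=V+\Pi
\]
the \emph{limit} of the sequence. It has the symmetries of the $u_k$, and $F(W)\leq2-\delta$. The set $K$ is monotone. Off the mirrors we have $W=V$, and Theorem \ref{thm:AC}(ii) applies there, because $h_k$ is supported within distance $\eta_k$ of the mirrors.

By monotonicity, the trace
\[
T(y,z)=\lim_{x\downarrow0}\one_K(x,y,z)\in\{0,1\}
\]
exists almost everywhere. After passing to a further subsequence, let $A_0$ and $A$ be the weak-$*$ limits in $L^\infty(\R^2)$ of $G(u_k)(0,y,z)$ and of $\int_0^\infty b_k(x)G(u_k)\,dx$. Since $G(u_k)$ is nondecreasing in $|x|$,
\begin{equation}
\label{eq:traces}
0\leq A_0\leq A\leq T .
\end{equation}

\subsection{Stationarity of the limit}

\begin{proposition}
\label{prop:stationary}
Let $W$ be the limit of an admissible sequence with $\kappa_k=\kappa>0$. Then $W$ is stationary in $\R^3$, and $\Theta(W,\cdot)\geq1$ at $N$ distinct points of the axis.
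\end{proposition}

\begin{proof}
By \eqref{eq:a} and $a_j\geq\kappa$, the $z_i$ are finite and distinct.

\emph{Step 1: points on the axis.}
Let $j$ be even. Since $a_j^k\geq\kappa$, the function $A$ does not vanish on $\R\times I_j$, and so neither does $T$. By monotonicity, there are $r_0>0$ and a set $Z_j\subset I_j$ of positive measure such that $K$ contains almost all of $\{|y|<r_0,\ z\in Z_j\}$. For odd $j$, the other mirror gives in the same way a set $Z_j\subset I_j$ such that almost all of $\{|x|<r_0,\ z\in Z_j\}$ lies outside $K$.

Choose two density points $\zeta_j^-<\zeta_j^+$ of $Z_j$ in $I_j$. For small $r$, both $K$ and its complement have positive measure in the box
\[
[r/2,r]^2\times[\zeta_{i-1}^+-r,\ \zeta_i^-+r].
\]
So the support of $W$ meets this box. Letting $r\to0$, we obtain points $q_i$ on the axis, for $1\leq i\leq N$, with heights in the disjoint intervals $[\zeta_{i-1}^+,\zeta_i^-]$. Each $q_i$ is a limit of points off the mirrors where $\Theta(W,\cdot)\geq1$. Hence $\Theta(W,q_i)\geq1$ as soon as $W$ is stationary near $q_i$.

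\emph{Step 2: the first variation.}
Let $Y=(Y^1,Y^2,Y^3)$ be a test field. Multiplying \eqref{eq:EL} by $Y\cdot\nabla u$ and integrating by parts, we get
\begin{multline*}
\delta_FV_u(Y)-\int\xi\,\dv_\gamma Y\,d\gamma+\int G(u)\dv_\gamma\big(\alpha b(x)Y\big)\,d\gamma\\
+\int(1-G(u))\dv_\gamma\big(\beta b(y)Y\big)\,d\gamma=0 .
\end{multline*}
We expand
\[
\dv_\gamma\big(\alpha b(x)Y\big)=\alpha b\Big(\dv_{e_1}Y-\frac12X\cdot Y\Big)+\alpha\,\pd_x(bY^1)+\alpha'bY^3,
\]
and similarly for the term with $\beta$. The first terms of these two expansions add up to $\delta_F\Pi_k(Y)$.

By symmetry, we may assume that $Y$ is equivariant under the two reflections. Then $Y^1$ is a smooth multiple of $x$, so $\pd_x(bY^1)\to0$ in $L^1$ by \eqref{eq:log}. Also $|\alpha'|,|\beta'|\leq3\sum_i\rho(z-z_i^k)$. The numbers $w_i^\pm$ are bounded, and we may assume that they converge; let $w_i=\lim w_i^+$. Using Proposition \ref{prop:critical}(ii), we obtain
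\begin{equation}
\label{eq:residual}
|\delta_FW(Y)|\leq C\sum_{i=1}^Nw_i\sup_{\{z=z_i\}}|Y^3| .
\end{equation}
It remains to prove that every $w_i$ vanishes.

\emph{Step 3: a nonzero force produces a flat piece.}
Suppose that $w_i>0$. Then both $w_i^+$ and $w_i^-$ are bounded below along the sequence. Hence there is a constant $c\in(0,1/2)$ such that, for large $k$,
\begin{itemize}
\item $G(u_k)\geq c$ at some point with $|x|\leq\eta_k$, $|y|\geq c$, and $|z-z_i^k|\leq\eta_k$,
\item $G(u_k)\leq1-c$ at some point with $|y|\leq\eta_k$, $|x|\geq c$, and $|z-z_i^k|\leq\eta_k$.
\end{itemize}
By monotonicity, each of these inequalities holds on the whole square $[\eta_k,c]^2$ at the corresponding height. Every vertical segment between these two squares therefore contains a point where $c\leq G(u_k)\leq1-c$. By Theorem \ref{thm:AC}(ii), the support of $W$ contains $(0,c)^2\times\{z_i\}$.

Off the mirrors, $W$ is integral and has mean curvature $-X^\perp/2$. By the locality of the mean curvature, $z_i=0$. This finishes the proof for even $N$, because then no $z_i$ is zero.

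\emph{Step 4: the flat piece at height zero.}
Suppose now that $N$ is odd and that $w_i>0$ for the index with $z_i=0$. By \eqref{eq:residual}, $\delta_FW(Y)=0$ whenever $Y^3$ vanishes on the plane $P_0=\{z=0\}$. Let $\widehat W$ be the average of $W$ and its reflection across $P_0$. To test $\widehat W$, it is enough to use fields that are equivariant under this reflection, and these have $Y^3=0$ on $P_0$. So $\widehat W$ is stationary in $\R^3$, with $F(\widehat W)\leq2-\delta$.

At points of $P_0$, the varifolds $W$ and $\widehat W$ have the same density, and it is less than $2$ by Lemma \ref{lem:huisken}. By Lemma \ref{lem:regular}, $W$ is an analytic surface of multiplicity one near each point of its support that lies in $P_0$ and off the mirrors. It contains a square in $P_0$. By analytic continuation and symmetry, it contains all of $P_0$.

Thus $\widehat W-P_0$ is a stationary varifold with $F\leq1-\delta$. Since $N\geq3$, some point $q$ from Step 1 is not the origin. The varifold $W$ is stationary near $q$, so $\Theta(W,q)\geq1$. The half-turn symmetry gives $\Theta(W,-q)\geq1$ as well. Hence $\Theta(\widehat W-P_0,q)\geq1$, which contradicts Lemma \ref{lem:huisken}.
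\end{proof}

\section{Removing the penalty}
\label{sec:proof}

We can now prove the statement from which the main theorems follow.

\begin{theorem}
\label{thm:N}
For every $N\geq3$, there is a monotone shrinker $M=\pd K$ with $F(M)\leq2-c_0/N$ that meets the axis in exactly $N$ points. If $N$ is odd, the half-turn $(x,y,z)\mapsto(y,x,-z)$ exchanges the two sides of $M$. If $N$ is even, $M$ is invariant under $z\mapsto-z$.
\end{theorem}

\begin{proof}
Take $\kappa_l\to0$ and let $W_l$ be the corresponding varifolds from Proposition \ref{prop:stationary}. A subsequence converges to a stationary varifold $W$ with $F(W)\leq2-\delta$. By Lemma \ref{lem:huisken}, $\Theta(W,\cdot)<2$ everywhere.

By a diagonal argument, $W$ is also the limit of an admissible sequence with $\kappa_k\to0$. We use the notation $V$, $\Pi$, $K$, $I_j$, $T$, $A$, $A_0$ for this sequence. We may assume that, for each $j$, the same alternative of Proposition \ref{prop:critical}(iv) holds for all $k$.

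We first show that $W$ has no mass on the mirror $\{x=0\}$. Since lines carry no mass, it suffices to consider the sets
\[
\Omega_j=\{x=0,\ y\neq0,\ z\in I_j\}.
\]
Near each point of $\Omega_j$, the functions $\alpha_k$ are eventually constant, and they converge to a constant $\bar\alpha$. So $\|\Pi\|=2\bar\alpha A\,dy\,dz$ on $\Omega_j$.

By \eqref{eq:tangent}, $|\nu_1|=1$ almost everywhere on the part of $V$ over $\Omega_j$. Since $\xi_k\to0$, the measure $|\nu_1|\,dV$ is the limit of $|\pd_xG(u_k)|\,dX$. By monotonicity,
\[
\int_{-r}^r|\pd_xG(u_k)|\,dx=2\big(G(u_k)(r,y,z)-G(u_k)(0,y,z)\big).
\]
Letting $k\to\infty$ and then $r\to0$, we find $\|V\|=2(T-A_0)\,dy\,dz$ on $\Omega_j$. Therefore $\|W\|=\theta\,dy\,dz$ on $\Omega_j$, where
\[
\theta=2(T-A_0)+2\bar\alpha A<2\quad\text{almost everywhere}.
\]
There are three cases.
\begin{itemize}
\item If $j$ is odd, or if $s_j^k=2$, then $\bar\alpha\geq2$. By \eqref{eq:traces}, $\theta\geq2T$. Hence $T=0$, and so $\theta=0$.
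\item If $j$ is even and $a_j^k=\kappa_k$, then $A=A_0=0$ on $\Omega_j$. Hence $\theta=2T$, and again $\theta=0$.
\item If $j$ is even and $s_j^k=0$, then $h_k$ eventually vanishes near each point of $\Omega_j$. By Theorem \ref{thm:AC}(ii), $W$ bounds $K$ there. Since $K$ is symmetric, $\pd^*K$ meets the mirror in a null set. So $\theta$ is an even integer, and $\theta=0$.
\end{itemize}
The mirror $\{y=0\}$ is treated in the same way, with the two phases and the two parities exchanged.

It follows that $W$ bounds $K$ in all of $\R^3$. By Lemma \ref{lem:regular}, $W$ is a monotone shrinker $M=\pd K$ of multiplicity one. It inherits the symmetry $u^*=u$. Proposition \ref{prop:points}, applied to the $W_l$, shows that $M$ meets the axis in at least $N$ points.

For the reverse inequality, recall that $T=0$ on $\Omega_j$ for odd $j$. So the part of the axis over $I_j$ does not meet the open set $K$. Likewise, the part over an even interval does not meet $\R^3\setminus\overline K$. Since $M$ crosses the axis transversally, it can do so only at the heights $z_1,\dots,z_N$.
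\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:two}]
Theorem \ref{thm:two} follows from Theorem \ref{thm:N} with $N=2g+2$ and Proposition \ref{prop:topology}. Taking $N=2g+1$, we obtain surfaces $M_g$ satisfying (i)--(v) of Theorem \ref{thm:one}. The line in (iv) lies in $M_g$ because the half-turn about it exchanges the two sides.

To prove (vi), let $V$ be the limit of a subsequence of the $M_g$. It is stationary, has the symmetries in (iv), and satisfies $F(V)\leq2$. It bounds a monotone set $K$, which the half-turn exchanges with its complement. Its support contains the two lines $\{|x|=|y|,\ z=0\}$.

Suppose that $\Theta(V,\cdot)<2$ everywhere and that $\Theta_\infty(V,\pm e_3)<2$. Then $V$ is a monotone shrinker, and by Lemma \ref{lem:ends} it meets the axis in finitely many points. This contradicts Proposition \ref{prop:points}, since $M_g$ meets the axis in $2g+1$ points.

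So $F(V)=2$, and the flow $\sqrt{-t}\,V$ has Gaussian density $2$ at some point $(X_0,t_0)\neq(0,0)$. The right side of \eqref{eq:huisken} then vanishes for all $t<t_0$. This gives $X_0\cdot\nu=0$ and $t_0X\cdot\nu=0$ almost everywhere on $V$. We may assume that $X_0\neq0$. Indeed, if $X_0=0$, then $V$ is a cone of density $2$. It must have another point of density $2$, since otherwise it would be a plane of multiplicity one, as in the proof of Lemma \ref{lem:regular}.

If $X_0$ is not vertical, the span of its images under the symmetries contains $e_1$ and $e_2$. Hence $\nu=\pm e_3$ almost everywhere. Testing $\delta_FV$ with $Y=ze_3$ shows that $V$ is supported in $\{z=0\}$, so it is this plane with multiplicity two. Then $K$ or its complement is a null set, which is impossible.

Therefore $\nu_3=0$ almost everywhere. Taking $Y=\varphi e_3$ in \eqref{eq:weak}, we see that $V$ is invariant under vertical translations. Its support thus contains the planes $\{|x|=|y|\}$. These already have Gaussian area $2$, so they are all of $V$. The convergence is smooth away from the axis by Allard's regularity theorem.
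\end{proof}

\end{document}
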